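# Skein modules at generic $q$ and holes of the character variety: hyperbolic counterexamples to the dimension conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** At $q=1$ and at roots of 1 the $R$-matrix acts through the geometry of flat connections. The dimension conjecture of Gunningham, Jordan and Safronov asserts that this geometry also governs generic $q$. For a homology sphere with finitely many $SL_2$-characters, it says that the dimension of the generic Kauffman bracket skein module is the number of characters, counted with multiplicity.

We begin with Dehn filling. For any manifold with torus boundary we prove that, outside finitely many slopes, the dimension is a piecewise linear function of the slope up to a parity term. For a class of knots we prove that it counts certain ideal points of the character variety along with the true characters. Our main result follows from this count: the conjecture is false. It fails, by an arbitrarily large amount, for infinitely many hyperbolic integral homology spheres obtained by surgery on explicit alternating knots.

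## § 1 Definitions

**1.1 Skein modules.** Manifolds are compact, connected and oriented. Let $\mathbb K:=\mathbb C(A)$ and $\hbar:=A+1$. Let $O$ be the localization of $\mathbb C[A]$ at $(\hbar)$, and $\widehat O$ its completion.

The skein module $S(M)$ is the $O$-module spanned by framed links in $M$ modulo the Kauffman relations. The crossing relation expresses the $R$-matrix of $U_q(\mathfrak{sl}_2)$, $q=A^2$, on the two-dimensional module. The *generic* skein module is $Sk(M):=\mathbb K\otimes_O S(M)$. We write $X(M):=\mathrm{Hom}(\pi_1M,SL_2)/\!/SL_2$ for the character scheme over $\mathbb C$, which may be non-reduced. We shall use three standard facts.

*(a)* The skein algebra $S(\Sigma)$ of a surface and the skein module of a handlebody are free over $O$ (cf. [Pr]).

*(b)* There is a natural isomorphism $S(M)/\hbar\cong\mathbb C[X(M)]$ (cf. [Bu], [PS]).

*(c)* Attaching a 2-handle divides $S(M)$ by the handle slides, and attaching a 3-handle has no effect. A Heegaard splitting gives $S(M)=S(H_1)\otimes_{S(\Sigma)}S(H_2)$ (cf. [Pr], [Mc]).

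**1.2 The dimension conjecture.** By [Re] and [Ga], the $R$-matrix action specializes at odd roots of 1, including $q=1$, to a birational Poisson map. By [KR], that map describes flat connections. Fact *(b)* is the counterpart of this for 3-manifolds, and [FFK] gives a version at roots of 1.

It is conjectured that nothing is lost in the specialization (cf. [GJS], § 6.3, and [GS], Conjecture D): for closed $M$, the dimension of $Sk(M)$ should be that of $HP^0_\#(M)$. This is the degree zero cohomology of the perverse sheaf of vanishing cycles on $\mathrm{Hom}(\pi_1M,SL_2)$, defined in [AM].

Let $M$ be an integral homology sphere with $X(M)$ finite. The trivial representation is then a reduced isolated point and contributes 1. An irreducible character contributes its Milnor number, which is the length of its local ring, times $\dim H^3(PSL_2(\mathbb C);\mathbb C)=1$. So the conjecture reads
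$$\dim_{\mathbb K}Sk(M)=\dim_{\mathbb C}\mathbb C[X(M)]. \tag{1.1}$$
This is proved in [DKS] when $X(M)$ is reduced and the skein module over $\mathbb Q[A^{\pm1}]$ is finitely generated. Theorem 4.5 shows that it fails in general.

**1.3 The torus.** Let $\mathcal T$ be the $\mathbb K$-algebra with basis $U^\gamma$, $\gamma\in\mathbb Z^2$, and product $U^\gamma U^\delta=A^{\det(\gamma,\delta)}U^{\gamma+\delta}$. Let $\sigma(U^\gamma):=U^{-\gamma}$. By [FG], the generic skein algebra of a torus $T$ is $\mathcal S:=\mathcal T^\sigma$, and a simple closed curve $\gamma$ is the element $U^\gamma+U^{-\gamma}$.

Let $B_\alpha$ be the generic skein module of the solid torus with meridian $\alpha$, as a right $\mathcal S$-module. Choose $\beta$ with $\det(\alpha,\beta)=1$. Then $B_\alpha$ has the basis $b_n=v(U^{n\beta}-U^{-n\beta})$, $n\ge1$, where $vU^\alpha=-v$ and $b_1$ is the empty link. With $b_0:=0$, the curves $\alpha$ and $\gamma_k:=\beta+k\alpha$ act by
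$$b_n\alpha=-(A^{2n}+A^{-2n})\,b_n,\qquad b_n\gamma_k=(-A^{2n-1})^k\,b_{n-1}+(-A^{-2n-1})^k\,b_{n+1}. \tag{1.2}$$

If $\partial N=T$, we denote by $N(\alpha)$ the Dehn filling along $\alpha$. "Almost all" means all but finitely many. We need the torus case of the finiteness and holonomicity theorem for manifolds with boundary.

**Theorem 1.4** ([JR]; cf. also [BD]). *If $\partial N$ is a torus, then $Sk(N)$ is a finitely generated $\mathcal S$-module, and each of its elements has a non-zero annihilator.* □

**1.5 Holes.** Let $N$ be the exterior of a knot in $S^3$, with meridian $\mu$ and longitude $\lambda$. Let $\xi,\eta$ be their eigenvalues on a common eigenvector, let $x:=\operatorname{tr}\mu$, and let $r\colon X(N)\to X(T)$ be the restriction. We call the knot *quasi-finite* if $x$ has finite fibres on $X(N)$, and we assume this in the present paragraph.

Let $X^\circ\subset X(T)$ be the smooth open set $x^2\neq4$. For $\alpha=p\mu+m\lambda$, let $D_\alpha\subset X(T)$ be the curve $\xi^p\eta^m=1$. It is the character scheme of the filling solid torus.

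Let $Y$ run over the one-dimensional components of $X(N)$ which contain an irreducible character. Let $\mathcal O_Y$ be the local ring of $X(N)$ at the generic point of $Y$, and $e_Y$ its length. In the smooth projective model of $Y$, let $\widehat Y$ be the set of points at which $r$ is regular with value in $X^\circ$. The map $\widehat Y\to X^\circ$ is finite.

**Definition 1.6** (cf. [CL]). *A* hole *is a point of some $\widehat Y$ at which a regular function on $Y$ has a pole.* □

Thus at a hole the boundary character converges while the character of the knot group diverges. Examples are known from [Ti] and [Ch].

For almost all $\alpha$, no $r(Y)$ lies in $D_\alpha$. For such $\alpha$, let $i_\alpha(P)$ be the order at $P\in\widehat Y$ of a local equation of $D_\alpha$, and set
$$I(\alpha):=\sum_Y e_Y\sum_{P\in\widehat Y}i_\alpha(P). \tag{1.3}$$
This way of counting on the completed curve goes back to [CGLS]. The sum includes the holes.

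## § 2 Some $\hbar$-calculus

**2.1.** A skein module need not be finitely generated over $O$, so its rank cannot be read off its reduction. The following lemma, a form of the local criterion of flatness, gives a lower bound instead. A subscript $0$ on an algebra or module denotes reduction modulo $\hbar$.

**Lemma 2.2.** *Let $\mathcal A$ be a flat $O$-algebra such that $\mathcal A_0$ is commutative and finitely generated. Let $E$ and $F$ be a right and a left $\mathcal A$-module, flat over $O$, with finitely generated reductions. Let $Z$ be a finite set of isolated points of the support of $E_0\otimes_{\mathcal A_0}F_0$, and put*
$$t_i:=\sum_{z\in Z}\dim\mathrm{Tor}_i^{\mathcal A_0}(E_0,F_0)_z.$$
*Then there are a finitely generated $\widehat O$-module $Q$ of rank at least $t_0-t_1$, and a map $E\otimes_{\mathcal A}F\to Q$ whose reduction is the projection onto $\bigoplus_{z\in Z}(E_0\otimes_{\mathcal A_0}F_0)_z$. In particular*
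$$\dim_{\mathbb K}\ \mathbb K\otimes_O(E\otimes_{\mathcal A}F)\ \ge\ t_0-t_1,$$
*and $Q$ is free if $t_1=0$.*

*Proof.* Taking direct sums, we may construct $Q$ for a single point $z$.

In $\mathcal A/\hbar^k$ we have $(\operatorname{ad}u)^k=0$ for every $u$. Hence the elements not vanishing at $z$ form a two-sided denominator set. Let $\mathcal A_{(k)},E_{(k)},F_{(k)}$ be the localizations of $\mathcal A/\hbar^k$, $E/\hbar^k$, $F/\hbar^k$. They are flat over $O/\hbar^k$, because localization is exact. Put $Q_k:=E_{(k)}\otimes_{\mathcal A_{(k)}}F_{(k)}$, so that $Q_{k+1}/\hbar^k=Q_k$.

Take a free resolution of $F_{(k)}$ over $\mathcal A_{(k)}$. By flatness it remains a resolution modulo $\hbar$. Tensoring it with $E_{(k)}$ gives a complex of flat $O/\hbar^k$-modules with $H_0=Q_k$, whose reduction has homology $\mathrm{Tor}_i(E_0,F_0)_z$. Therefore $Q_k$ is minimally generated by $t_0$ elements, and $\dim\mathrm{Tor}_1^{O/\hbar^k}(Q_k,\mathbb C)\le t_1$. So $Q_k$ has at least $t_0-t_1$ free summands.

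The module $Q:=\varprojlim Q_k$ thus has $t_0$ generators and rank at least $t_0-t_1$. For any $Z$, the map $\widehat O\otimes_O(E\otimes_{\mathcal A}F)\to Q$ is onto by Nakayama's lemma. □

**Proposition 2.3.** *Let $M$ be closed, and let $\chi$ be an irreducible character which is isolated in $X(M)$, with local ring $\mathcal O_\chi$. Then the specialization $S(M)\to\mathcal O_\chi$ kills the torsion of $S(M)$. Moreover $\dim Sk(M)\ge\sum_\chi\dim\mathcal O_\chi$, the sum being over all such $\chi$.*

*Proof.* Choose a Heegaard splitting of genus $g$. At $\chi$, the scheme $X(\Sigma)$ is smooth of dimension $6g-6$, and the $X(H_i)$ are smooth of dimension $3g-3$. Their intersection is isolated, so the equations of one form a regular sequence on the other, and $t_1=0$. Apply Lemma 2.2 and the facts in 1.1. □

The analogue of this proposition at roots of 1 is in [FFK].

## § 3 Dehn filling of skein modules

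**3.1.** We first show that at generic $q$ a Dehn filling is a tensor product over $\mathcal S$. This needs a proof, because handle slides involve arcs in $T$ as well as closed curves. The statement is closely related to the description of the skein category of $T$ in [GJV]. We give a direct argument.

**Theorem 3.2.** *If $\partial N$ is a torus, gluing gives an isomorphism $B_\alpha\otimes_{\mathcal S}Sk(N)\cong Sk(N(\alpha))$.*

*Proof.* Mark two points in a small disc on the bottom of $T\times[0,1]$. Let $\mathcal P$ be the generic skein module of tangles ending at these points. It is a left $\mathcal S$-module by stacking on top.

Place the two points on a closed geodesic of class $\alpha$. They cut it into a short arc $e_0$ and a long arc $e$. Every handle slide replaces $e_0\circ w$ by $e\circ w$, for some tangle $w$ in $N$. It is therefore enough to prove
$$b_1\otimes e=b_1\otimes e_0\quad\text{in }B_\alpha\otimes_{\mathcal S}\mathcal P. \tag{3.1}$$
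Indeed, $y\mapsto b_1\otimes y$ then descends from $Sk(N)$ to $Sk(N(\alpha))$, and it is inverse to gluing since $b_1$ generates $B_\alpha$.

We work first in $\mathcal P/\mathcal Se_0$. Let $\delta$ be a primitive vector with a chosen argument, that of $\alpha$ being $0$. Turn the disc through this argument, twisting the two legs as it turns. Let $e_\delta$ be the long arc of the geodesic of class $\delta$, attached to these legs.

A further turn through $\pi$ adds one crossing and two half twists. Modulo $\mathcal Se_0$ it multiplies $e_\delta$ by $\kappa=-A^{\pm4}$. We shall use only that $\kappa^2\ne1$. If $\det(\gamma,\delta)=1$, smoothing the single crossing gives
$$\gamma\, e_\delta=A\,e_{\delta+\gamma}+A^{-1}e_{\delta-\gamma},$$
where the new arguments differ from that of $\delta$ by less than $\pi$. Put $f_k:=e_{\beta+k\alpha}$, with argument in $(0,\pi)$. We obtain
$$\alpha f_k=Af_{k+1}+A^{-1}f_{k-1},\qquad \gamma_ke=A\kappa^{-1}f_{k-1}+A^{-1}f_{k+1}, \tag{3.2}$$
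$$\gamma_1f_0=A\,e_{2\beta+\alpha}+A^{-1}\kappa\, e,\qquad \gamma_0f_1=A\,e+A^{-1}e_{2\beta+\alpha}. \tag{3.3}$$

Tensor (3.2) with $b_2$ and use (1.2). The first relation shows that
$$b_2\otimes f_k=(-A^3)^kF+(-A^{-5})^kF'$$
for some elements $F,F'$. Comparing the coefficients of $(-A^3)^k$ in the second gives
$$b_1\otimes e=-(A^2+A^{-2}\kappa^{-1})\,F.$$
Next eliminate $e_{2\beta+\alpha}$ from (3.3) and tensor with $b_1$. This gives
$$(A^{-2}\kappa-A^2)\;b_1\otimes e=-\,b_2\otimes(A^{-4}f_0+Af_1)=(A^4-A^{-4})\,F.$$
The last two formulas yield $(\kappa^{-1}-\kappa)F=0$. Hence $F=0$, and $b_1\otimes e=0$ in $B_\alpha\otimes_{\mathcal S}(\mathcal P/\mathcal Se_0)$.

Thus $b_1\otimes e=b\otimes e_0$ in $B_\alpha\otimes_{\mathcal S}\mathcal P$, for some $b\in B_\alpha$. Closing both sides by a short arc from below gives $b_1\alpha=-(A^2+A^{-2})\,b$. So $b=b_1$, which is (3.1). □

The next result shows that generic dimensions depend on the slope in a very regular way. The use of the crossed product $\Lambda$ below in skein theory comes from [BS]. Dehn fillings are studied in [DKS] and [Ki] under an integral finite generation hypothesis, which we do not make.

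**Theorem 3.3.** *Let $\partial N$ be a torus. There are finitely many $\delta_i\in\mathbb Z^2$ and $c_i\in\mathbb Q$, and a function $c\colon(\mathbb Z/2)^2\to\mathbb Q$, such that for almost all $\alpha$*
$$\dim Sk(N(\alpha))=\sum_i c_i\,|\det(\alpha,\delta_i)|+c(\alpha\bmod2).$$

*Proof.* The ring $\Lambda:=\mathcal T\rtimes\langle\sigma\rangle$ is simple and noetherian, and so is Morita equivalent to $\mathcal S$. Its involutions $s_\delta:=U^\delta\sigma$ satisfy $U^\gamma s_\delta U^{-\gamma}=s_{\delta+2\gamma}$. The module $B_\alpha$ corresponds to the one induced from the character $\sigma\mapsto-1$, $U^\alpha\mapsto-1$ of the infinite dihedral group $\langle s_0,s_\alpha\rangle$. Its groups $\mathrm{Tor}_0$ and $\mathrm{Tor}_1$ with a module $E$ are direct summands of the cokernel and the kernel of $U^\alpha+1$ on $E$.

Let $E$ be finitely generated and torsion. Choose non-zero elements of $\mathcal T$ annihilating a finite set of generators over $\mathcal T$. If no edge of their Newton polygons is parallel to $\alpha$, then $E$ is finitely generated over $\mathbb K[U^{\pm\alpha}]$. Its torsion over this ring is a finite-dimensional $\mathcal T$-module, hence zero. So for almost all $\alpha$ we have $\mathrm{Tor}_1=0$ and $d_\alpha(E):=\dim\mathrm{Tor}_0<\infty$.

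Consequently $d_\alpha$ is additive on any given exact sequence, for almost all $\alpha$. By Theorems 1.4 and 3.2, it suffices to check the formula on generators of the Grothendieck group $G$ of finitely generated torsion modules. We use the localization sequence
$$K_1(\operatorname{Frac}\mathcal S)\longrightarrow G\longrightarrow G_0(\Lambda)\xrightarrow{\ \mathrm{rank}\ }\mathbb Z.$$

The image of $K_1$ is generated by the modules $\mathcal S/\mathcal Sa$, $a\ne0$. Let $d$ be the maximum of $\det(\alpha,\cdot)$ on the Newton polygon of $a$. For almost all $\alpha$, the leading term of $b_na$ is a non-zero multiple of $b_{n+d}$. So $d_\alpha=d$, which has the required form because the polygon is centrally symmetric.

By Moody's induction theorem [Mo], $G_0(\Lambda)$ is generated by the modules induced from finite subgroups of $\mathbb Z^2\rtimes\mathbb Z/2$, that is, by the classes $[\Lambda(1\pm s_\delta)]$. For $\gamma$ primitive, let $E$ be induced from the character $s_\delta\mapsto\epsilon$, $s_{\delta+\gamma}\mapsto\epsilon'$ of $\langle s_\delta,s_{\delta+\gamma}\rangle$. Its class is
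$$[\Lambda(1+\epsilon s_\delta)]+[\Lambda(1+\epsilon's_{\delta+\gamma})]-[\Lambda].$$
Modulo such classes all the generators coincide, so these classes generate the kernel of the rank.

Finally, by Mackey's formula, $2d_\alpha(E)$ equals $|\det(\alpha,\gamma)|$ plus a sum of signs. There is one sign for each class common to $\{0,\alpha\}$ and $\{\delta,\delta+\gamma\}$ modulo 2, namely the product of the two characters on that class of involutions. This sum depends only on $\alpha\bmod2$. □

We now compare the generic dimension with geometry. The next lemma is the classical half of the comparison.

**Lemma 3.4.** *Let $N$ be the exterior of a quasi-finite knot, and let $\chi\in X(N)$ be irreducible with $x^2\ne4$. Then the local ring $\mathcal O_\chi$ is Cohen–Macaulay of dimension one.*

*Suppose $r(\chi)\in D_\alpha$ and no $r(Y)$ lies in $D_\alpha$, and let $f$ be a local equation of $D_\alpha$. Then the local ring of $X(N(\alpha))$ at $\chi$ is $\mathcal O_\chi/(f)$. Its length is $\sum_Ye_Y\sum_P i_\alpha(P)$, where $P$ runs over the points of $\widehat Y$ above $\chi$.*

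*Proof.* Split $N$ along a surface $\Sigma$ of genus $g$ into a handlebody $H$ and a compression body $C$, with $\pi_1C=\mathbb Z^2*F_{g-1}$. Then $X(N)=X(H)\cap X(C)$ inside $X(\Sigma)$.

The scheme $\mathrm{Hom}(\mathbb Z^2,SL_2)$ is smooth of dimension 4 where $x^2\ne4$. So $X(H)$, $X(C)$, $X(\Sigma)$ are smooth at $\chi$, of dimensions $3g-3$, $3g-2$, $6g-6$. Quasi-finiteness gives $\dim X(N)\le1$. Hence $X(N)$ is a local complete intersection of dimension one at $\chi$.

In any infinitesimal deformation of the representation, $\mu$ and $\lambda$ are simultaneously diagonalizable. So the filling relation is the single equation $f=0$. The formula for the length is [Fu], Lemma A.2.7 and Example 1.2.3. □

So the characters of a filling account for the points in (1.3) other than the holes. The generic skein module accounts for all of them.

**Theorem 3.5.** *If $N$ is the exterior of a quasi-finite knot, then $\dim Sk(N(\alpha))\ge I(\alpha)$ for almost all $\alpha$.*

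*Proof.* *Step 1: the specialization $S(N)\to\mathcal O_Y$ kills torsion.*

Infinitely many points of $Y$ lie over the curves $D_{p\mu+\lambda}$ with $p$ large. Indeed, on a smooth projective curve covering $Y$ on which $\xi,\eta$ are defined, the degree of $\xi^p\eta-1$ tends to infinity with $p$, since $\xi$ is not constant. On the other hand, its order of vanishing at any given point stays bounded, as one sees from its logarithmic differential $p\,d\xi/\xi+d\eta/\eta$.

Let $\varphi\in\mathbb C[X(N)]$ be the reduction of a torsion element of $S(N)$, and suppose $\varphi\ne0$ in $\mathcal O_Y$. Then $\mathcal O_Y/(\varphi)$ has length $e'<e_Y$. Choose one of the points $\chi$ just found such that Lemma 3.4 applies, $\chi$ lies on no other component, and $\chi$ is neither an embedded nor an isolated point of the subscheme $\varphi=0$.

Let $\nu>0$ be the intersection number of $Y$ with $f=0$ at $\chi$. Then $\mathcal O_\chi/(f)$ has length $e_Y\nu$, while $\mathcal O_\chi/(f,\varphi)$ has length $e'\nu$. But Proposition 2.3, applied to the filled manifold, says that $\varphi\in(f)$. This is a contradiction.

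*Step 2: a lattice.*

By Step 1, the image $\overline S$ of $S(N)$ in $Sk(N)$ maps to $\bigoplus_Y\mathcal O_Y$. The image of this map spans the sum over $\mathbb C(x)$, and the sum is finite-dimensional over $\mathbb C(x)$. By Theorem 1.4 we can choose a finitely generated $S(T)$-submodule $V\subset\overline S$ which spans $Sk(N)$ over $\mathbb K$, and whose image spans $\bigoplus_Y\mathcal O_Y$ over $\mathbb C(x)$.

Each generator of $V$ is killed by a non-zero element of $S(T)$. Since $V$ has no $\hbar$-torsion, we may take this element non-zero modulo $\hbar$. Thus $V_0=V/\hbar V$ is a coherent sheaf on $X(T)$ with support of dimension at most one. By the choice of $V$, its 1-cycle satisfies
$$[V_0]\ \ge\ \sum_Ye_Y\,r_*[\widehat Y]\qquad\text{on }X^\circ. \tag{3.4}$$
The holes enter here, because the support of a coherent sheaf is closed.

*Step 3: filling.*

For almost all $\alpha$, the curve $D_\alpha$ meets the support of $V_0$ in a finite set. Let $Z$ be the part of this set in $X^\circ$. Apply Lemma 2.2 with $\mathcal A=S(T)$, with $E$ the skein module of the solid torus, and with $F=V$.

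On $X^\circ$ the curve $D_\alpha$ is a Cartier divisor. Hence $t_0-t_1$ is its intersection number with $[V_0]$ there ([Fu], Lemma A.2.7). By (3.4) and the projection formula, $t_0-t_1\ge I(\alpha)$. By Theorem 3.2, $\mathbb K\otimes_O(E\otimes_{\mathcal A}V)=Sk(N(\alpha))$. □

## § 4 The failure of the dimension conjecture

**4.1 The knots.** A *box* of $k$ crossings is the two-strand braid with $k$ positive crossings, drawn vertically. At any height we label its strands by the Wirtinger generators $a,b$ for the downward orientation. They are meridians or inverse meridians, and $c=ab$ is the loop around the box. One crossing changes the labels to
$$\mathcal R(a,b):=(aba^{-1},\,a).$$
This is the specialized braiding of [Ga], written in the holonomy variables of [KR].

Place a box of 3 crossings to the left of a box of $l$ crossings. Join their adjacent upper ends, and also their adjacent lower ends. Call this tangle $G_l$. Its group is generated by $g_1,g_2,g_3$, and the lower labels are given by
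$$(g_1',\,g_2'^{-1})=\mathcal R^3(g_1,\,g_2^{-1}),\qquad (g_2',\,g_3'^{-1})=\mathcal R^l(g_2,\,g_3^{-1}). \tag{4.1}$$
The upper ends of $G_l$ carry $(g_1,g_3^{-1})$, and the lower ends carry $(g_1',g_3'^{-1})$. Since $\mathcal R$ preserves products, $z:=g_i^{-1}g_i'$ does not depend on $i$.

For $n\ge14$ even, stack $G_5$, then $G_4$, then a box of $n$ crossings, from top to bottom. Let $K_n$ be the closure of this stack, taken as for a braid. It is a knot with $n+15$ crossings.

The diagram is alternating. Its Tait graph has two vertices joined by $n$ edges, and two further vertices joined to these by $(3,5)$ and by $(3,4)$ edges. So the diagram is reduced and prime, and is not that of a $(2,k)$ torus knot. By [Me], $K_n$ is hyperbolic.

**4.2 Trace formulas.** Let $c=\mathrm{diag}(s,s^{-1})$ with $s\neq\pm1$, and put $u=s+s^{-1}$. The matrices $a\in SL_2$ with $\operatorname{tr}a=\operatorname{tr}(a^{-1}c)=x$ all have diagonal entries $sx/(1+s)$ and $x/(1+s)$. The product of their off-diagonal entries is
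$$\theta(u):=\frac{x^2}{u+2}-1.$$
Suppose $\theta(u)\ne0$. If $a,a'$ are two such matrices and $\tau$ is the ratio of their upper right entries, then
$$\operatorname{tr}(a^{-1}a')-2=\theta(u)\,(2-\tau-\tau^{-1}). \tag{4.2}$$

If $c=ab$ with $a,b$ of trace $x$, then $\mathcal R$ replaces $a$ by $ca^{-1}$, and this has $\tau=-s$. So for $(a',b')=\mathcal R^k(a,b)$ we get
$$\operatorname{tr}(a^{-1}a')-2=(x^2-2-u)\,P_k(u),\qquad P_k(u):=\frac{2-(-s)^k-(-s)^{-k}}{2+u}. \tag{4.3}$$
Here $P_k$ is a polynomial of degree $k-1$, and $P_3=(u-1)^2$. By density, (4.3) holds for all pairs $a,b$ of trace $x$. We also see that $\mathcal R^k$ fixes $(a,b)$ whenever $(-s)^k=1$ and $s\ne\pm1$.

**Proposition 4.3.** *The knot $K_n$ is quasi-finite.*

*Proof.* Otherwise there is a curve of characters on which $x$ is constant. Let $F$ be the algebraic closure of its function field, and consider the corresponding representation over $F$. Reducible characters of a knot group are determined by $x$, so this representation is irreducible. In particular no meridian is central. We obtain a contradiction by showing that its character takes values in $\mathbb C$.

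*Step 1: the characters of the two tangles are constant.*

In either tangle put $u_{ij}:=\operatorname{tr}(g_ig_j^{-1})$ and $w:=\operatorname{tr}z$. The trace $u:=u_{13}$ is the same for both. Fix a valuation of $F$ trivial on $\mathbb C$, and write $\deg$ for the order of pole.

Suppose $\deg w=d>0$. By (4.3), $\deg u_{12}=d/3$ and $\deg u_{23}=d/l$. Apply (4.2) to the three matrices $g_i^{-1}$, with $z$ in place of $c$. Since $\theta(w)$ is a unit and the ratios $\tau$ multiply, we find $\deg u=d\,(1/3\pm1/l)>0$.

Now suppose $\deg u>0$, and apply (4.2) with $c=g_1g_3^{-1}$. Passing through a tangle multiplies the upper right entry of the left label by some $\tau$ with $|\deg\tau|=\max(\deg w,0)$. Passing through the last box multiplies it by $(-s)^n$. The product of the three factors is 1. By the previous paragraph, therefore,
$$n\in\{0,\ \pm\tfrac{15}8,\ \pm\tfrac{15}2\}+\{0,\ \pm\tfrac{12}7,\ \pm12\}.$$
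The only integers in this set are $0$ and $\pm12$, so this is impossible.

Hence $u$ has no poles, and then neither do $w$, $u_{12}$, $u_{23}$. All these traces are constant. So the images $\Gamma_5,\Gamma_4$ of the two tangle groups have constant characters. Together they generate the whole image. Both contain the group $\Delta$ generated by the four end labels of either tangle.

*Step 2: suppose the four end labels of $G_l$ are upper triangular. Then (4.1) has at most one upper triangular solution $g_2$ with a given diagonal.*

The equations are affine in the upper right entry of $g_2$. Consider a box of $k$ crossings, and let $t=\xi^{\pm2}$. Up to a non-zero factor, the coefficient of this entry in the outer lower label is
$$1-t+\dots+(-t)^{k-1}$$
if the two upper labels have the same diagonal. If they have inverse diagonals, it is $1-t$ for $k$ even, and $(j+1)t-j$ for $k=2j+1$.

For $k=3$ the coefficient can vanish only if $t^{\pm1}\in\{e^{i\pi/3},2\}$. For $k=4$ it can vanish only if $t^4=1$. For $k=5$ it can vanish only if $t^5=-1$ or $t^{\pm1}=3/2$. So it is non-zero in at least one of the two boxes.

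*Step 3: the case where one of $\Gamma_5,\Gamma_4$ is reducible.*

If both were reducible, their invariant lines would differ, and $\Delta$ would be diagonal. By Step 2 both groups would then be diagonal, which is absurd.

If just one is reducible, conjugate the other into $SL_2(\mathbb C)$. The invariant line of the reducible one is an eigenline of a non-central constant matrix. By Step 2 its generator $g_2$ is constant too. So the whole character is constant.

*Step 4: the case where both are irreducible.*

We may assume that $\Gamma_5$ and $h\Gamma_4h^{-1}$ lie in $SL_2(\mathbb C)$, for some $h\in GL_2(F)$. Complex representations which are conjugate over $F$ are conjugate over $\mathbb C$, so we may take $h$ to centralize $\Delta$. If $\Delta$ is non-abelian, then $h$ is scalar and we are done.

Suppose $\Delta$ is abelian. In either tangle $g_1$ and $g_3$ have the same eigenlines, so $g_2$ shares none with them. Then $z$ is central, for the following reasons.

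- If $z$ were diagonal and non-central, then $g_1$ would be diagonal, so $\theta(w)=0$ and $g_2$ would be triangular.
- If $\pm z$ were a non-trivial unipotent, then $x=\pm2$, and $\operatorname{tr}(g_1z)=x$ would force $z$ to be unipotent. Then $\operatorname{tr}(g_2(z-1))=0$ would make $g_2$ preserve the eigenline of $z$.

Thus $z=\pm1$, and the minus sign requires $x=0$. In each of the two boxes, the irreducible pair of labels is fixed by $\mathcal R^{2k}$, which is conjugation by $c^k$. So $c^k=\pm1$ there. It follows that $u_{12}=\pm1$, with $u_{12}=1$ if $z=1$ by (4.3). It also follows that
$$u_{23}^2\in\{0,2\}\ \text{ in }G_4,\qquad u_{23}^2=\tfrac12(3\pm\sqrt5)\ \text{ in }G_5.$$

On the other hand, the upper labels of the two tangles agree up to a common sign. So the traceless part of $g_3$ is $\nu$ times that of $g_1$, with the same $\nu$ in both tangles. Then $u_{23}-x^2/2=\nu\,(u_{12}-x^2/2)$, and $u_{23}^2$ is the same in both. This is a contradiction. □

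We fix the direction of the longitude $\lambda$ by formula (4.4) below, and write $K_n(1/m):=N(\mu+m\lambda)$.

**Proposition 4.4.** *Let $\ell\ge7$ be prime, $n=2\ell$, and $30m\equiv1\pmod\ell$. Then $K_n$ has at least $(\ell-1)/2$ holes lying over $D_{\mu+m\lambda}$.*

*Proof.* *The longitude.* In a box with upper labels $a,b$ and $k=2j$ crossings, the labels of the two strands get conjugated by $c^ja^{-j}$ and $c^jb^{-j}$. For $k=2j+1$ they get conjugated by $c^ja^{-j}$ and $c^{j+1}b^{-j-1}$. Powers of a strand's own label change the longitude only by powers of $\mu$.

Let $c_3,c_5$ be the loops around the boxes of $G_5$, let $c_3',c_4$ be those of $G_4$, and let $c$ be that of the last box. Let $\mu$ be the upper left label of $G_5$, and follow the knot downwards from there. Both strands run downwards in the boxes of 3 crossings, and upwards in those of 4 and 5 crossings. In the last box they run in opposite directions. So the homology classes of $c_3,c_3',c_5,c_4,c$ are $2,2,-2,-2,0$, and
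$$\lambda=\big(c^{\ell}\,c_3'^{\,2}\,c_4^{-2}\,c_3'\;c_3^{2}\,c_5^{-2}\,c_4^{-2}\,c^{-\ell}\,c_5^{-3}\,c_3\big)\,\mu^{-30}. \tag{4.4}$$

*The representations.* Let $s$ be a primitive $\ell$-th root of 1. Put $u=s+s^{-1}$ and $\phi=(1+\sqrt5)/2$. Over the algebraic closure of $\mathbb C(x)$, choose $a,b,g,h\in SL_2$ of trace $x$ with
$$\operatorname{tr}(ab)=u,\qquad \operatorname{tr}(ag^{-1})=\operatorname{tr}(ah^{-1})=1,\qquad \operatorname{tr}(gb)=\phi,\qquad \operatorname{tr}(hb)=0.$$
To see that they exist, identify each matrix with its traceless part, in the three-dimensional space with the trace form $(\ ,\ )$. The Gram determinant of $a,b$ is
$$\mathrm{Gr}(a,b)=(x^2-2-u)(u-2)\ne0.$$
So the conditions determine the projections of $g,h$ to the plane of $a,b$. They determine the orthogonal components $g^\perp,h^\perp$ up to sign.

Give both tangles the upper labels $(a,b)$. Take $g_2=g$ in $G_5$ and $g_2=h$ in $G_4$. By 4.2 every box fixes its labels, so we obtain an irreducible representation of the knot group. Its character is the generic point of one of the curves $Y$. In this representation
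$$c^\ell=1,\qquad c_3^3=c_3'^{\,3}=c_5^5=c_4^2=-1.$$
Thus (4.4) gives $\lambda=-\mu^{-30}$, that is, $\eta=-\xi^{-30}$.

*The pole.* Since $1-30m$ is an odd multiple of $\ell$, one of the square roots $\xi_0$ of $s$ satisfies $\xi_0\,(-\xi_0^{-30})^m=1$. Put $x_0=\xi_0+\xi_0^{-1}$, so that $x_0^2=u+2\ne4$. At $x=x_0$ we have $(a,a)=(a,b)=(b,b)=u/2-1$. Hence $\mathrm{Gr}(a,b)=0$ there, while
$$\mathrm{Gr}(a,b,g)=(1-u/2)(u+1-\phi)^2,\qquad \mathrm{Gr}(a,b,h)=(1-u/2)(u+1)^2.$$
Both numbers are non-zero, because $u$ has degree at least 3 over $\mathbb Q$. Therefore
$$(g^\perp,h^\perp)^2=\frac{\mathrm{Gr}(a,b,g)\,\mathrm{Gr}(a,b,h)}{\mathrm{Gr}(a,b)^2}$$
has a pole at $x_0$.

Fix a valuation above $x=x_0$. The two signs of $h^\perp$ give values of $\operatorname{tr}(gh)$ which differ by $2(g^\perp,h^\perp)$. So for at least one sign, $\operatorname{tr}(gh)$ has a pole at this valuation. The boundary character there is finite and lies in $D_{\mu+m\lambda}\cap X^\circ$, so we have found a hole.

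The $(\ell-1)/2$ values of $u$ give different curves $Y$, hence different holes. □

We can now prove the main result.

**Theorem 4.5.** *Let $\ell\ge7$ be prime. For almost all integers $m$ with $30m\equiv1\pmod\ell$, the manifold $M=K_{2\ell}(1/m)$ is a hyperbolic integral homology sphere, the scheme $X(M)$ is finite, and*
$$\dim_{\mathbb K}Sk(M)\ \ge\ \dim_{\mathbb C}\mathbb C[X(M)]+\frac{\ell-3}2.$$
*In particular the dimension conjecture is false, and the difference between its two sides is unbounded on hyperbolic integral homology spheres.*

*Proof.* Hyperbolicity for almost all $m$ follows from Thurston's Dehn surgery theorem [Th].

Since $H_1(M)=0$, the only reducible character of $M$ is the trivial one, and it is a reduced isolated point.

By Proposition 4.3, the knot has finitely many irreducible characters with $x^2=4$. Each of them extends over at most one of our fillings. Indeed, two relations $\mu\lambda^m=\mu\lambda^{m'}=1$ would force $\lambda=\pm1$ and then $\mu=\pm1$. So for almost all $m$, every non-trivial character of $M$ is irreducible with $x^2\neq4$.

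For almost all $m$, moreover, no $r(Y)$ lies in $D_\alpha$, where $\alpha=\mu+m\lambda$. Lemma 3.4 then shows that $X(M)$ is finite. It also shows that $\dim\mathbb C[X(M)]-1$ is a sum of terms of (1.3), none of which comes from a hole. By Proposition 4.4,
$$I(\alpha)\ \ge\ \dim\mathbb C[X(M)]-1+\frac{\ell-1}2.$$
Theorem 3.5 completes the proof. □

For example, (1.1) fails for almost all the surgeries $1/m$ with $m\equiv4\pmod7$ on the 29-crossing knot $K_{14}$.

A conjecture of Marché (cf. [DW]) predicts that the skein module of a closed manifold over $\mathbb Z[A^{\pm1}]$ is the direct sum of a free module and of torsion modules. It is known to fail for the reducible manifold $\mathbb{RP}^3\#\mathbb{RP}^3$ (cf. [Ba]). Our examples show that restricting to hyperbolic manifolds does not repair it.

**Corollary 4.6.** *For the manifolds of Theorem 4.5, the skein module over $\mathbb Z[A^{\pm1}]$ modulo its torsion is neither free nor finitely generated.*

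*Proof.* Otherwise the image of $S(M)$ in $Sk(M)$ would be a free $O$-module. Its rank would then be at most $\dim S(M)/\hbar=\dim\mathbb C[X(M)]$, contrary to Theorem 4.5. □

**4.7.** We have proved a lower bound for these skein modules, and have not determined their exact dimension. The finite set of excluded slopes depends on the lattice in the proof of Theorem 3.5, and we have not made it explicit. A hole gives rise to a closed essential surface in the knot exterior (cf. [CL]), so the method produces no counterexample from a small knot.

For knots, the analogous expectation is the AJ conjecture. It was recently disproved for Whitehead doubles of torus knots in [LLS], where the recurrence acquires an extra factor. The present argument is independent of that one. It involves no essential torus, and the extra dimensions come from missing points of curves which do belong to the character variety.
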